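\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\E}{\mathrm E}
\renewcommand{\P}{\mathrm P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dd}{\mathrm d}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\sfp}{\mathsf p}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\newcommand{\step}[2]{\medskip\noindent\textbf{(Step #1) - #2.}}

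\begin{document}

\title[]{Superdiffusivity for the Gaussian directed polymer in the full low-temperature regime for dimensions $d\geq 3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the directed polymer with Gaussian steps in a Gaussian environment of finite range. We prove that it is superdiffusive whenever the quenched free energy is smaller than the annealed one: for every $K$, the probability that a polymer of length $N$ ends within distance $K\sqrt N$ of the origin tends to zero. This holds in every dimension, and in particular for $d\geq3$ at every temperature below the critical one. In the same regime we prove that the free energy is twice continuously differentiable and that the energy of the polymer satisfies a quenched central limit theorem.

\medskip\noindent\textsc{R\'esum\'e.} Pour le polym\`ere dirig\'e \`a pas gaussiens dans un environnement gaussien de port\'ee finie, nous \'etablissons la surdiffusivit\'e en toute dimension et \`a toute temp\'erature inf\'erieure \`a la temp\'erature critique. Dans ce r\'egime, l'\'energie libre est de classe $C^2$ et l'\'energie v\'erifie un th\'eor\`eme central limite \`a environnement fix\'e.
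\end{abstract}

\keywords{Directed polymer, superdiffusivity, strong disorder, Kardar-Parisi-Zhang universality}
\subjclass{Primary: 82B44}
\maketitle
\tableofcontents

\section{Introduction and results}

The subject of this paper is the directed polymer in dimensions $d\geq3$, at temperatures where the disorder dominates. We use the version of the model with continuous space that was considered in \cite{P00,M04}. Let $X=(X_n)_{n\geq0}$ be a random walk started at the origin, whose increments $\Delta X_n=X_n-X_{n-1}$ are standard Gaussian vectors in $\R^d$, and denote its law by $\P$. Let $(\xi_n)_{n\geq1}$ be independent white noises on $\R^d$, with law $\bbP$. Fix a smooth, even function $j\geq0$, supported in the unit ball, with $\int j^2=1$. The environment is
\[
\omega_n(x):=\xi_n(j_x),\qquad j_x:=j(\cdot-x).
\]
It is i.i.d.\ in time and stationary in space. Its covariance $R=j*j$ has finite range and satisfies $0\leq R\leq R(0)=1$. The energy, the polymer measure and the partition function at inverse temperature $\beta>0$ are
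\[
H_N:=\sum_{n=1}^N\omega_n(X_n),\qquad
\frac{\dd\mu_{N,\beta}}{\dd\P}:=\frac{e^{\beta H_N}}{Z_{N,\beta}},\qquad
Z_{N,\beta}:=\E\big[e^{\beta H_N}\big].
\]
We write $\la\cdot\ra$ for the average under $\mu_{N,\beta}$, and set
\[
F_N(\beta):=\bbE[\log Z_{N,\beta}],\qquad f(\beta):=\lim_{N\to\infty}\frac{F_N(\beta)}N .
\]
The free energy $f$ is convex, and $f(\beta)-\beta^2/2$ is non-positive and non-increasing. Thus $f(\beta)<\beta^2/2$ exactly when $\beta$ exceeds
\[
\beta_c:=\sup\{\beta\geq0\colon f(\beta)=\beta^2/2\}.
\]
For $d\geq3$ one has $0<\beta_c<\infty$. Positivity comes from the usual second moment computation, and finiteness from the fractional moment bound \eqref{tree} below.

The high-temperature side of this transition is now well understood, mostly for the nearest-neighbour model on $\Z^d$. Imbrie-Spencer \cite{IS88} and Bolthausen \cite{B89} proved diffusivity in the $L^2$-regime. Comets-Yoshida \cite{CY06} extended it to the weak disorder phase, where the martingale $Z_{N,\beta}e^{-N\beta^2/2}$ has a positive limit. (For our model, tightness of $X_N/\sqrt N$ in that phase is immediate, because paths ending beyond $K\sqrt N$ contribute at most $d/K^2$ to the mean of the martingale.) Lygkonis-Zygouras \cite{LZ22} and Cosco-Nakajima-Nakashima \cite{CNN22} obtained Edwards-Wilkinson fluctuations in the whole $L^2$-regime, and \cite{LZ22} raises the problem of going further. Since then, Junk \cite{J22} has found the fluctuation exponent in the rest of the weak disorder phase. Junk-Lacoin have shown that on $\Z^d$ this phase is exactly $\beta\leq\beta_c$ \cite{JL24a,JL25}, and that a local limit theorem holds throughout it \cite{JL26}.

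All of these results take place on the spatial scale $\sqrt N$. For $\beta>\beta_c$ one expects a Kardar-Parisi-Zhang regime, in which the polymer wanders much further. In $d=1$ this was proved for the present model by Petermann \cite{P00}, see also \cite{BTV08}, and the exact exponent is known for solvable models \cite{BQS11,S12}. In higher dimensions it was proved by Lacoin \cite{L11} for environments with sufficiently long-range correlations. For short-range environments in $d\geq3$, we know of no earlier proof of superdiffusivity at any temperature. The heuristics are not unanimous either. Some theories predict the diffusive exponent in high dimensions \cite{MBD95}, and in the limit $d\to\infty$ Ben Arous-Kivimae \cite{BK26} find superdiffusivity only for long-range correlations. Our main result is that the diffusive scale is lost as soon as $\beta>\beta_c$.

\begin{theorem}\label{main}
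Let $d\geq1$ and $\beta>\beta_c$. Then, for every $K<\infty$,
\[
\sup_{x\in\R^d}\ \bbE\Big[\mu_{N,\beta}\big(|X_N-x|\leq K\sqrt N\big)\Big]\xrightarrow[N\to\infty]{}0 .
\]
In particular $\bbE\la|X_N|^2\ra/N\to\infty$. At the same time, $\bbE\big\la|X_N-\la X_N\ra|\big\ra=o(\sqrt N)$.
\end{theorem}

So in a typical environment the endpoint lies within $o(\sqrt N)$ of a point whose distance from the origin is much larger than $\sqrt N$.

The proof also gives access to the thermodynamics of the low-temperature phase. Convexity leaves room for countably many jumps of $f'$, and says little about $f''$. The regularity of the polymer free energy beyond $\beta_c$ is recorded as an open problem in \cite{BC20b}. Our second result excludes second-order as well as first-order transitions there, and shows that one kind of Gaussian fluctuation persists at all low temperatures.

\begin{theorem}\label{energy}
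Let $d\geq1$. The free energy $f$ is of class $C^2$ on $(\beta_c,\infty)$. On this interval $0<f''\leq1$ and
\[
\frac1N\,\bbE\Big[\Var_{\mu_{N,\beta}}(H_N)\Big]\xrightarrow[N\to\infty]{}f''(\beta),\qquad\text{locally uniformly.}
\]
Moreover, for every $\beta>\beta_c$, the law of $(H_N-\la H_N\ra)/\sqrt N$ under $\mu_{N,\beta}$ converges weakly, in $\bbP$-probability, to the centered Gaussian law with variance $f''(\beta)$.
\end{theorem}

We end this introduction by stating what is not proved here. Theorem \ref{main} comes without a rate, so it does not show that the wandering exponent is strictly larger than $1/2$. Both theorems use the shear invariance of Gaussian steps, and do not cover the nearest-neighbour walk. Finally, we do not address the analyticity of $f$ on $(\beta_c,\infty)$.

\section{Outline, main ideas and comparison to the literature}

Let $X,X'$ be independent samples of the polymer in the same environment, and let $D_n=X_n-X'_n$. Shear invariance forces the mean square of $D_N$ to be exactly $2dN$ at every temperature. This is the statistical tilt symmetry of \cite{SVBO88,FH91}. We use the same symmetry to show that the averaged density of a coordinate of $X_N$ is at most $\bbE\la|D_N|\ra/(2N)$. Superdiffusivity then follows if $D_N$ is typically $o(\sqrt N)$, that is, if its mean square is carried by rare environments, as in the picture of Fisher-Huse \cite{FH91}.

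It is known that at low temperature two samples are close with positive probability, and that the polymer concentrates on a bounded number of regions \cite{CH02,CSY03,BC20a,BC20b}. We need more, namely that they are close with probability near one. This is false on a tree \cite{DS88}, so the proof has to use the finite dimension of space. It has two parts.

The first part concerns the growth rate $\gamma(m)$ of $\bbE[Z_{N,\beta}^m]$, for $0<m\leq1$. On a tree $\gamma(m)=mf$ for small $m$. We show that in $\R^d$ this never happens when $\beta>\beta_c$. Otherwise there would be a critical exponent $m_c<1$, and we could insert into the environment short blocks that contain an exceptionally good stretch of path. Such blocks can be taken so rare that a diffusive region typically contains none, and then the freedom to choose the insertion times outweighs their cost. The idea of playing the entropy in time against the polynomial volume of space is due to Junk and Lacoin \cite{J22,JL24a,JL24b}, who apply it to moments of order larger than one.

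The second part shows that if the two samples are far apart with positive probability, then $\gamma(m)=mf$ for some $m>0$. A Gaussian integration by parts, in the spirit of Ghirlanda-Guerra \cite{GG98}, shows that the weight $w$ of the region visited by the polymer has a Beta$(1-m,m)$ law. We then resample the environment in that region during $\ell$ units of time. Resampling preserves the law of the environment, and together with the Beta law this bounds the $m$-th moment of the factor by which the weight of the region changes. That moment is roughly $e^{(\gamma(m)-mf)\ell}$. The mechanism is related to the quasi-stationary states of Ruzmaikina-Aizenman \cite{RA05}.

For Theorem \ref{energy} we exchange pieces of $X$ and $X'$. For Gaussian steps, the choice of which sample is which at each time is an Ising chain whose couplings depend only on $D$. Its Fortuin-Kasteleyn clusters \cite{FK72} are short because the samples are close. To pass from short clusters to small variances, we observe that the environment seen from the polymer has a log-concave law, jointly with the steps, and apply the inequalities of Pr\'ekopa and Brascamp-Lieb \cite{Pr73,BL76}. Brascamp-Lieb inequalities in the disorder variables have recently been used for mean-field spin glasses, see \cite{BM26,H26}, where the argument is traced to Aronow and Lopatto.

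\section{Superdiffusivity for $X_N$}

In this section we prove Theorem \ref{main}. We drop $\beta$ from the notation when possible. Let $\bP$ be the joint law of the environment and of the two samples $X,X'$, and let $\la\cdot\ra'$ be the average over $X'$ alone. We write $Z_N(\mathcal A)=\E[e^{\beta H_N}\ind_{\mathcal A}]$ and $Q_z=z+[0,1)^d$ for $z\in\Z^d$. The density of $X_n$ under $\P$ is $p_n$, and $p=p_1$. Constants $c,C$ may depend on $d$ and $j$, and locally uniformly on $\beta$.

We use three standard tools. The first is Gaussian concentration \cite{Led01}: if $G$ is an $a$-Lipschitz function of the noise for the $L^2$ norm, then
\begin{equation}\label{conc}
\log\bbE\big[e^{\lambda(G-\bbE G)}\big]\leq\lambda^2a^2/2 .
\end{equation}
It applies to $\log Z_N$ with $a=\beta\sqrt N$. The second is the entropy inequality
\begin{equation}\label{entineq}
\nu(G)\leq\Ent(\nu\,|\,\nu')+\log\nu'(e^G),
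\end{equation}
for probability measures $\nu,\nu'$. The third is Gaussian integration by parts. Let $g=(g_n)_{n\leq N}$ be functions in $L^2(\R^d)$ which depend only on $X$, let $\xi(g)=\sum_n\xi_n(g_n)$, and put $O(X,X')=\sum_n\int g_n\,j_{X'_n}$. Integrating by parts for fixed $X$ gives
\begin{equation}\label{ibp}
\bE[\xi(g)\Psi]=\bE[\partial_g\Psi]+\beta\,\bE\big[\Psi\,\big(O(X,X)-\la O(X,X')\ra'\big)\big],
\end{equation}
for $\Psi=\Psi(\xi,X)$ that is smooth, with polynomial growth, in the direction $g$. The choice $g_n=j_{X_n}$, $\Psi=1$ gives $F_N'=\bE[H_N]\leq\beta N$. Since $F_N\geq0$, this and \eqref{entineq} imply
\begin{equation}\label{apriori}
\bbE\big[\Ent(\mu_N\,|\,\P)\big]=\beta F_N'-F_N\leq\beta^2N,\qquad \sum_{n=1}^N\bE|\Delta X_n|^2\leq CN .
\end{equation}

Shear invariance takes the following form. For $h\in(\R^d)^N$, let $\bar h_n=h_1+\dots+h_n$ and $\omega^h_n(x)=\omega_n(x+\bar h_n)$. Then $\omega^h$ has the same law as $\omega$, and
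\begin{equation}\label{shear}
\E\Big[e^{\beta H_N(\omega,X)+\sum_nh_n\cdot\Delta X_n}\,G(X)\Big]=e^{|h|^2/2}\,\E\Big[e^{\beta H_N(\omega^h,X)}\,G(X+\bar h)\Big].
\end{equation}

\begin{lemma}\label{tilt}
For $0\leq a\leq b\leq N$, any unit vector $e$, $x\in\R$ and $u>0$,
\begin{align}
\bE|D_b-D_a|^2&=2d(b-a),\label{thermal}\\
\bP(x-u<e\cdot X_N\leq x)&\leq\frac{u}{2N}\,\bE|D_N|.\label{density}
\end{align}
\end{lemma}

\begin{proof}
Let $\phi(\theta)=\log\la e^{\theta e\cdot(X_b-X_a)}\ra$. By \eqref{shear}, $\bbE\phi(\theta)=\theta^2(b-a)/2$, and the law of the tilted variance $\phi''(\theta)$ does not depend on $\theta$. Taking expectations in $\phi(1)+\phi(-1)=\int_{-1}^1(1-|\theta|)\phi''(\theta)\dd\theta$ gives $\bbE\phi''(0)=b-a$. Since $\phi''(0)=\frac12\la(e\cdot(D_b-D_a))^2\ra$, summing over a basis yields \eqref{thermal}.

Let $\nu^\theta$ be the law of $y=e\cdot X_N$ under $\mu_N$, tilted by $e^{\theta y}$. By \eqref{shear}, it is distributed as $\nu^0$ translated by $\theta N$. The derivative of $\nu^\theta(y>x)$ in $\theta$ is the covariance of $y$ and $\ind_{y>x}$ under $\nu^\theta$. This is at most $\frac12\iint|y-y'|\,\dd\nu^\theta\dd\nu^\theta$, whose expectation is at most $\frac12\bE|D_N|$. Integrating over $\theta\in[0,u/N]$ gives \eqref{density}.
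\end{proof}

The functions $\log t$ and $t^m$, for $m\in(0,1]$, are concave. By the Markov property, $F_N$ and $\log\bbE[Z_N^m]$ are therefore superadditive, so that $f=\sup_NF_N/N$ and
\[
\gamma(m):=\lim_{N\to\infty}\frac1N\log\bbE[Z_N^m]=\sup_N\frac1N\log\bbE[Z_N^m].
\]
The ratio $\gamma(m)/m$ is non-decreasing and at least $f$, and $\gamma(1)=\beta^2/2$. The two parts of the proof are the following.

\begin{proposition}[No freezing]\label{nofreeze}
If $\beta>\beta_c$, then $\gamma(m)>mf$ for every $m\in(0,1]$.
\end{proposition}

\begin{proposition}[The two samples are close]\label{close}
Let $\sfp_{N,\beta}(r):=\frac1N\sum_{n=1}^N\bP(|D_n|>r)$. For every compact set $I\subset(\beta_c,\infty)$,
\[
\lim_{r\to\infty}\ \limsup_{N\to\infty}\ \sup_{\beta\in I}\ \sfp_{N,\beta}(r)=0 .
\]
\end{proposition}

Both proofs use the partition function of a bridge,
\[
B_{a,b}(x,y):=\E\Big[e^{\beta\sum_{a<n<b}\omega_n(X_n)}\,\Big|\,X_a=x,\ X_b=y\Big],\qquad B_\ell:=B_{0,\ell}(0,0).
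\]
A Gaussian bridge is a straight line plus a bridge from $0$ to $0$. Hence $B_{a,b}(x,y)$ has the law of $B_{b-a}$, for all $x,y$. Expanding the Gaussian kernels of the first and last steps shows that $\log B_{a,b}(x,y)+(|x|^2+|y|^2)/2$ is convex in $(x,y)$. Consequently,
\begin{equation}\label{harnack}
\sup_{Q_z\times Q_{z'}}\log B_{a,b}\leq\frac d4+\max\big\{\log B_{a,b}(v)\colon v\text{ a vertex of }Q_z\times Q_{z'}\big\}.
\end{equation}

\begin{lemma}\label{bridge}
For $m\in(0,1]$ there is $c_m>0$ such that, for all $\ell\geq1$,
\[
\bbE[\log B_\ell]\leq f\ell,\qquad c_m\ell^{-d/2}e^{\gamma(m)\ell}\leq\bbE[B_\ell^m]\leq\bbE[Z_\ell^m]\leq e^{\gamma(m)\ell}.
\]
\end{lemma}

\begin{proof}
The upper bounds follow from Jensen's inequality, applied to $Z_\ell=\E[B_{0,\ell}(0,X_\ell)e^{\beta\omega_\ell(X_\ell)}]$. For the lower bound we use the fractional moment method of \cite{CV06}. Decompose $Z_{k\ell}$ according to the cubes that contain $X_\ell,\dots,X_{k\ell}$, and bound each factor by its supremum over those cubes. Since $t\mapsto t^m$ is subadditive, \eqref{harnack} gives, as $k\to\infty$,
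\begin{equation}\label{tree}
e^{\gamma(m)\ell}\leq C\,\bbE[B_\ell^m]\ \bbE\Big[\sup_{Q_0}e^{m\beta\omega_1}\Big]\sum_{z\in\Z^d}\ \sup_{x\in Q_0,\,y\in Q_z}p_\ell(y-x)^m,
\end{equation}
with $C$ depending only on $d$. The last sum is at most $C_m\ell^{d/2}$.
\end{proof}

Taking $\ell=1$ and $m=1/\beta$ in \eqref{tree} gives $f(\beta)=O(\beta\log\beta)$ as $\beta\to\infty$, which shows that $\beta_c<\infty$.

\begin{lemma}\label{typical}
For every $\eps>0$ and compact $I\subset(0,\infty)$,
\[
\lim_{\ell\to\infty}\ \limsup_{N\to\infty}\ \sup_{\beta\in I}\ \frac1N\sum_{t=0}^{N-\ell}\bP\Big(\log B_{t,t+\ell}(X_t,X_{t+\ell})>(f+\eps)\ell\Big)=0 .
\]
\end{lemma}

\begin{proof}
Fix $a\in\{0,\dots,\ell-1\}$. Let $t_k=a+k\ell$, for $0\leq k\leq K$, be the times of this form in $[0,N]$. Let $\zeta=(\zeta_k)$ be the sequence of cubes that contain the points $X_{t_k}$. A random vector in $\Z^d$ with second moment $v$ has Shannon entropy at most $C\log(2+v)$. By \eqref{apriori} and concavity, the entropy of $\zeta$ under $\bP$ is thus at most $CK\log\ell$. This also bounds the mutual information between $\zeta$ and the environment.

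Let $\varrho$ be the number of $k<K$ for which $\sup\log B_{t_k,t_{k+1}}>(f+\eps)\ell$, the supremum being over $\zeta_k\times\zeta_{k+1}$. For a deterministic $\zeta$ these events are independent. By \eqref{harnack}, \eqref{conc} and Lemma \ref{bridge}, each has probability at most $e^{-c_\eps\ell}$ when $\ell$ is large. Apply \eqref{entineq} with $G=c_\eps\ell\varrho$, comparing the joint law of $(\xi,\zeta)$ with the product of its marginals. We obtain $c_\eps\ell\,\bE[\varrho]\leq CK\log\ell+K\log2$. Summing over $a$ bounds the quantity in the statement by $C_\eps\ell^{-1}\log\ell$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nofreeze}]
Suppose that $\gamma(m)=mf$ for some $m\in(0,1]$, and let $m_c$ be the supremum of such $m$. As a supremum of continuous functions, $\gamma$ is lower semicontinuous. Hence $\gamma(m)=mf$ for all $m\leq m_c$. Since $\gamma(1)>f$, we have $m_c<1$. Set $\kappa=(d+2)/m_c$ and choose
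\[
0<m<m_c<m_1<m_2\leq1\qquad\text{with}\qquad \kappa(m_2-m)\leq\tfrac14 .
\]

\step{1}{Rich blocks} Let $c_0=\inf_{x,y\in Q_0}p(y-x)$. For a block of times $J=\{a+1,\dots,a+L\}$ and $z\in\Z^d$, define
\[
U(J,z):=c_0\,e^{-fL}\int\ind_{x_{a+1}\in Q_z}\ind_{x_{a+L}\in Q_z}\prod_{n=a+2}^{a+L}p(x_n-x_{n-1})\prod_{n\in J}e^{\beta\omega_n(x_n)}\,\dd x_n .
\]
Its law depends only on $L$, and we write $U_L=U(\{1,\dots,L\},0)$. By the choice of $c_0$, we have $U(J\cup J',z)\geq U(J,z)U(J',z)$ for adjacent blocks. We also have $U_L\leq e^{-fL}Z_L$, so that $\bbE[U_L^{m_c}]\leq1$. On the other hand, Jensen's inequality and Lemma \ref{bridge} give
\[
\bbE[U_L^{m_1}]\geq cL^{-d/2}e^{-m_1fL}\,\bbE[B_{L-1}^{m_1}]\xrightarrow[L\to\infty]{}\infty .
\]
There must then exist $L_0\geq2$ and $a_0>0$ with $\bbP(U_{L_0}\geq e^{a_0})\geq e^{-m_2a_0}$. Indeed, otherwise $\bbE[U_L^{m_1}]\leq1+m_1/(m_2-m_1)$ for all $L\geq2$. For an integer $k$, put $L=kL_0$ and $A=e^{ka_0}$. Concatenating $k$ blocks, and using Markov's inequality for the upper bound, we get
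\begin{equation}\label{twosided}
A^{-m_2}\leq\bbP(U_L\geq A)\leq A^{-m_c}.
\end{equation}
Let $n=\lfloor A^{1/\kappa}/L\rfloor$ and $N=nL$. As $k\to\infty$, we have $N\sim A^{1/\kappa}$ and $n=N^{1-o(1)}$.

Divide $\{1,\dots,N+dL\}$ into $n+d$ blocks of length $L$. Call a block $J$ \emph{rich} if $U(J,z)\geq A$ for some $|z|\leq2\sqrt N\log N$. By \eqref{twosided}, this has probability at most $C(\sqrt N\log N)^dN^{-d-2}$. The number $\varrho$ of rich blocks is therefore binomial with mean at most one, for large $k$, and all its moments are bounded. Let $W=e^{-f(N+dL)}Z_{N+dL}$. Since $\bbE[W^{m_c}]\leq1$ and $m<m_c$, H\"older's inequality gives
\begin{equation}\label{upper}
\bbE\big[W^m\varrho^d\big]\leq C,\qquad\text{uniformly in }k.
\end{equation}
We will contradict this bound.

\step{2}{Restriction to the diffusive region} Let $\mathcal G=\{\max_{t\leq N}|X_t|\leq\sqrt N\log N\}$. For a unit vector $e$ and $t\leq N$, bound $\ind_{e\cdot X_t>r}$ by $e^{(r/N)(e\cdot X_t-r)}$ and use \eqref{shear}. This gives
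\[
\bbE\big[Z_N(e\cdot X_t>r)^m\big]\leq e^{-mr^2/(2N)}\,\bbE[Z_N^m].
\]
Take $r=\sqrt{N/d}\,\log N$, and sum over $t$ and the $2d$ coordinate directions. By subadditivity of $t\mapsto t^m$ and Lemma \ref{bridge}, for large $k$,
\begin{equation}\label{base}
\bbE\big[Z_N(\mathcal G)^m\big]\geq\tfrac12\bbE[Z_N^m]\geq cN^{-d/2}e^{mfN}.
\end{equation}

\step{3}{Insertion} Start from an environment made of $n$ blocks. Choose $d$ of them, and insert a new independent block immediately before each of the chosen ones. Call the new blocks $J_1,\dots,J_d$. The result is an environment of length $N+dL$ with law $\bbP$. Different choices lead to different sets $\{J_1,\dots,J_d\}$.

Consider a path in $\mathcal G$ which steps from $x$ to $y$ at the $i$-th place of insertion, and let $Q_{z_i}$ contain $(x+y)/2$. For $u,v\in Q_{z_i}$, both $|u-x|^2$ and $|y-v|^2$ are at most $|y-x|^2/2+2d$. Hence $p(u-x)p(y-v)\geq c\,p(y-x)$. Extending the path through $J_i$ by all paths that start and end in $Q_{z_i}$, we obtain
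\[
Z_{N+dL}\geq Z_N(\mathcal G)\sum_{z_1,\dots,z_d}q(z_1,\dots,z_d)\prod_{i=1}^d c\,e^{fL}\,U(J_i,z_i).
\]
Here $Z_N(\mathcal G)$ refers to the original $n$ blocks, and $q$ is the law of $(z_i)$ under their polymer measure conditioned on $\mathcal G$. It is supported on $|z_i|\leq2\sqrt N\log N$. By concavity of $t\mapsto t^m$,
\[
W^m\,\ind_{\{J_1,\dots,J_d\text{ are rich}\}}\geq c\,e^{-mfN}Z_N(\mathcal G)^m\sum_{z_1,\dots,z_d}q(z_1,\dots,z_d)\prod_{i=1}^dA^m\,\ind_{U(J_i,z_i)\geq A}.
\]
The new blocks are independent of each other and of $(Z_N(\mathcal G),q)$. By \eqref{twosided} and \eqref{base}, the right-hand side has expectation at least $cN^{-d/2}A^{-d(m_2-m)}\geq cN^{-3d/4}$. Summing over the $\binom nd$ choices gives
\[
\bbE\big[W^m\varrho^d\big]\geq c\binom ndN^{-3d/4}=N^{d/4-o(1)},
\]
which contradicts \eqref{upper}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{close}]
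Suppose that the statement fails. Then there are $N_k\to\infty$ and $\beta_k\to\beta>\beta_c$ such that $\sfp(r):=\lim_k\sfp_{N_k,\beta_k}(r)$ exists for every integer $r$, and
\[
\sfp_\infty:=\lim_{r\to\infty}\sfp(r)>0 .
\]
Below, $f$ and $\gamma$ are evaluated at $\beta$. Put $m_*=\sfp_\infty/2$ and $\eps=\frac12(\gamma(m_*)/m_*-f)$. By Proposition \ref{nofreeze}, $\eps>0$.

Fix a large integer $\ell$. Given also an integer $M$ and a number $\Lambda>2$, let $t$ be uniform in $\{0,\dots,N_k-\ell-M\}$. Partition $\R^d$ into boxes of side $\Lambda$, with a uniformly random offset. Both choices are independent of everything else and are included in $\bP$. Let
\[
\chi:=\ind\big\{\log B_{t,t+\ell}(X_t,X_{t+\ell})\leq(f+\eps)\ell\big\}.
\]
By Lemma \ref{typical} and the continuity of the free energy, if $\ell$ is large enough then, for every $M$,
\begin{equation}\label{chi}
\limsup_k\bP(\chi=0)\leq\sfp_\infty/4 .
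\end{equation}
By \eqref{apriori}, for each fixed $i\leq\ell+M$ the increment $X_{t+i}-X_t$ is tight as $k\to\infty$. The bound on its second moment depends on $i$ but not on $M$ or $\Lambda$.

\step{1}{Resampling one box} For a box $b$, let $\cT_b$ be the set of paths that come within distance one of $b$ at some time in $[t,t+\ell)$, and let $w_b=\mu_N(\cT_b)$. Let $\xi'$ be an independent copy of $\xi$. Replace $\xi_n$ by $\xi'_n$ inside $b$, for $t<n<t+\ell$, and denote by $H^b$ and $\mu^b$ the resulting energy and polymer measure. Paths outside $\cT_b$ keep their energy. Therefore
\[
\mu^b(\cT_b)=w_b\,G_{w_b}(V_b),\qquad G_w(x):=\frac{x}{wx+1-w},\qquad V_b:=\big\la e^{\beta_k(H^b-H_N)}\,\big|\,\cT_b\big\ra .
\]
Let $B'(x,y)$ be $B_{t,t+\ell}(x,y)$ computed with the noise $\xi'$. Let $B'_b(x,y)$ be the contribution to it of those bridges whose intermediate points are at distance more than one from the complement of $b$. Note that $\{X_t\in b\}\subset\cT_b$. Conditioning on the path outside $(t,t+\ell)$, we get
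\[
V_b\geq\big\la U_b\ind_{X_t\in b}\,\big|\,\cT_b\big\ra,\qquad U_b:=\frac{B'_b(X_t,X_{t+\ell})}{B_{t,t+\ell}(X_t,X_{t+\ell})}.
\]
The function $G_w$ is increasing and concave, and $G_w(0)=0$. Hence $\mu^b(\cT_b)\geq\la G_{w_b}(U_b)\ind_{X_t\in b}\ra$. Resampling preserves the law of the noise, so $\mu^b(\cT_b)$ and $w_b$ have the same mean. Moreover, a path belongs to at most $2^d\ell$ of the sets $\cT_b$.

We sum over the boxes. From now on $b$ denotes the box that contains $X_t$, and $w=w_b$, $\cT=\cT_b$, $\widetilde B=B'_b(X_t,X_{t+\ell})$. We have shown that
\begin{equation}\label{resample}
\bE\Big[\chi\,G_w\big(\widetilde B\,e^{-(f+\eps)\ell}\big)\Big]\leq2^d\ell .
\end{equation}

\step{2}{An overlap with two values} Let $\eta>0$, and choose an integer $r$ with $\sfp(r)\leq\sfp_\infty+\eta$. For any fixed $i$ and $r'$ we then have $\limsup_k\bP(r<|D_{t+i}|\leq r')\leq\eta$. The increments $D_{t+i}-D_t$ are tight, so we deduce that, for any fixed $i$ and $r'$,
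\begin{equation}\label{gap}
\limsup_k\bP\big(|D_t|\leq r,\ |D_{t+i}|>r\big)\leq\eta,\qquad
\limsup_k\bP\big(|D_t|>r,\ |D_{t+i}|\leq r'\big)\leq\eta .
\end{equation}
Choose an even $\varphi\in C_c^\infty(\R^d)$ such that $\varphi*j$ takes values in $[0,1]$, equals $1$ on $\{|x|\leq r\}$ and vanishes on $\{|x|\geq r+3\}$. Define
\[
g_n:=\frac1M\,\varphi(\cdot-X_n)\,\ind_{t+\ell<n\leq t+\ell+M},\qquad\Gamma:=\xi(g).
\]
We choose $M$ so large that $\|g\|^2=\|\varphi\|_2^2/M\leq\eta$. The overlap that appears in \eqref{ibp} is
\[
O(X,X')=\frac1M\sum_{n=t+\ell+1}^{t+\ell+M}(\varphi*j)(D_n),\qquad O(X,X)=1 .
\]
By \eqref{gap}, $\limsup_k\bE\big|O(X,X')-\ind_{|D_t|\leq r}\big|\leq2\eta$.

Next we choose $\Lambda$ so large that $2dr/\Lambda\leq\eta$ and
\begin{equation}\label{unrestrict}
\limsup_k\bP\big(B'(X_t,X_{t+\ell})-\widetilde B>\eta\big)\leq\eta .
\end{equation}
This is possible for the following reason. The mean over $\xi'$ of the difference in \eqref{unrestrict} is at most $e^{\beta_k^2\ell/2}$ times the probability that the free bridge comes within distance one of the complement of $b$. That probability is small for large $\Lambda$, since $X_{t+\ell}-X_t$ is tight and the offset is uniform.

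If $|D_t|\leq r$, then $X'\in\cT$ unless $X_t$ is within distance $r$ of the boundary of $b$. Conversely, if $X'\in\cT$, then $|D_t|\leq\sqrt d\Lambda+1+\max_{i<\ell}|X'_{t+i}-X'_t|$, and this bound is tight. It follows that
\begin{equation}\label{twovalues}
\limsup_k\bE\big|O(X,X')-\ind_{\cT}(X')\big|\leq4\eta,\qquad\limsup_k\big|\bE[w]-(1-\sfp_\infty)\big|\leq3\eta .
\end{equation}

\step{3}{The law of the weight} We apply \eqref{ibp}. The variable $\chi$ does not depend on the noise at times later than $t+\ell$, so it is constant in the direction $g$. We also have $\partial_g\Gamma=\|g\|^2\leq\eta$ and
\[
\partial_gw=\beta_k\big(\la\ind_{\cT}\,O\ra'-w\la O\ra'\big).
\]
By \eqref{twovalues}, for large $k$ we may replace $\la O\ra'$ by $w$, and $\partial_gw$ by $\beta_kw(1-w)$, with an error at most $C\eta$ in $L^1(\bP)$. The choice $\Psi=\tanh\Gamma$ shows that $\Gamma$ is tight, uniformly in $\eta\leq1$. Now take $\Psi=w^q\psi(\Gamma,\chi)$, where $q\geq0$ is an integer and $\psi$ is smooth with compact support. This gives
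\begin{equation}\label{gg}
\limsup_k\Big|\bE\Big[\psi(\Gamma,\chi)\Big(\Big(\frac\Gamma{\beta_k}-1+w\Big)w^q-qw^q(1-w)\Big)\Big]\Big|\leq C_{q,\psi}\,\eta .
\end{equation}

Keep $\ell$ fixed, and let $k\to\infty$ and then $\eta\to0$ along subsequences, so that $(w,\Gamma,\chi,\widetilde B)$ converges in law. We use the same letters for the limit, and put $\mathfrak m=\Gamma/\beta$. The variable $B'(X_t,X_{t+\ell})$ is independent of $(w,\Gamma,\chi)$, since its conditional law is that of $B_\ell$ whatever the endpoints. By \eqref{unrestrict}, the limit $\widetilde B$ has the law of $B_\ell$ and is independent of $(w,\mathfrak m,\chi)$.

By \eqref{gg}, the conditional moments $M_q=\bE[w^q\,|\,\mathfrak m,\chi]$ satisfy
\[
(q+1)M_{q+1}=(q+1-\mathfrak m)M_q,\qquad q\geq0 .
\]
The case $q=0$ shows that $\mathfrak m=1-M_1\in[0,1]$, and then $\bE[\mathfrak m]=\sfp_\infty$ by \eqref{twovalues}. Solving the recursion and summing the binomial series gives
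\[
\bE\big[(1-uw)^{-1}\,\big|\,\mathfrak m,\chi\big]=(1-u)^{\mathfrak m-1}
\]
for $|u|<1$, and hence for all $u<1$ by analyticity. With $u=1-x$, this reads
\begin{equation}\label{beta}
\bE\big[G_w(x)\,\big|\,\mathfrak m,\chi\big]=x^{\mathfrak m},\qquad x>0 .
\end{equation}

\step{4}{Conclusion} By Fatou's lemma, \eqref{resample} holds for the limit. Together with \eqref{beta} and independence, it becomes
\[
\bE\Big[\chi\,\big(\widetilde B\,e^{-(f+\eps)\ell}\big)^{\mathfrak m}\Big]\leq2^d\ell .
\]
For $m\in[m_*,1]$ and large $\ell$, Lemma \ref{bridge} and the definition of $\eps$ give
\[
\bbE[B_\ell^m]^{1/m}\geq\bbE[B_\ell^{m_*}]^{1/m_*}\geq e^{(f+3\eps/2)\ell}.
\]
Since $\mathfrak m\leq1$ has mean $\sfp_\infty$, we have $\bP(\mathfrak m\geq m_*)\geq\sfp_\infty/2$. By \eqref{chi}, $\bP(\mathfrak m\geq m_*,\chi=1)\geq\sfp_\infty/4$. Therefore
\[
\tfrac14\,\sfp_\infty\,e^{m_*\eps\ell/2}\leq2^d\ell
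\]
for all large $\ell$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $\eta\in(0,1)$ and $r>0$. There is an integer $n\in[(1-\eta)N,N]$ with $\bP(|D_n|>r)\leq\sfp_{N,\beta}(r)/\eta$. By \eqref{thermal} and Cauchy-Schwarz,
\[
\bE|D_N|\leq\bE|D_N-D_n|+r+\bE\big[|D_n|\ind_{|D_n|>r}\big]\leq\sqrt{2d\eta N}+r+\sqrt{2dN\,\sfp_{N,\beta}(r)/\eta}.
\]
Divide by $\sqrt N$, and let $N\to\infty$, then $r\to\infty$, then $\eta\to0$. Proposition \ref{close} gives $\bE|D_N|=o(\sqrt N)$, which implies the last assertion of the theorem by Jensen's inequality. Finally, by \eqref{density},
\[
\sup_x\bP\big(|X_N-x|\leq K\sqrt N\big)\leq K\,\frac{\bE|D_N|}{\sqrt N}\xrightarrow[N\to\infty]{}0 .\qedhere
\]
\end{proof}

\section{Gaussian fluctuations for the energy}

We now prove Theorem \ref{energy}. Recall that $F_N''=\bbE[\Var_{\mu_N}(H_N)]$. The plan is to condition the polymer on its positions at a sparse set of times, which makes the energy a sum of independent terms.

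For an integer $L\geq2$, let $v_t$ be the variance of $\sum_{t<n<t+L}\omega_n(X_n)$ under $\mu_N$, conditionally on $X_t$ and $X_{t+L}$. For $a\in\{0,\dots,L-1\}$, let $T_a$ be the set of $t\in a+L\Z$ with $0\leq t\leq N-L$. Let $\cS_a$ be the set of times in $\{1,\dots,N\}$ that belong to none of the intervals $(t,t+L)$, $t\in T_a$. By the Markov property,
\[
V_a(\beta):=\bE\Big[\Var_{\mu_N}\big(H_N\,\big|\,X_n,\ n\in\cS_a\big)\Big]=\sum_{t\in T_a}\bE[v_t].
\]
The first step is to show that this conditioning loses little of the variance.

\begin{proposition}\label{local}
For all $\beta>0$ we have $V_a\leq F_N''\leq N$. For every compact $I\subset(\beta_c,\infty)$,
\[
\eps_L:=\limsup_{N\to\infty}\ \sup_{\beta\in I}\ \frac1N\Big(F_N''(\beta)-\frac1L\sum_{a=0}^{L-1}V_a(\beta)\Big)\xrightarrow[L\to\infty]{}0 .
\]
\end{proposition}

The second step is to show that sums of local quantities along the polymer concentrate and depend continuously on the temperature.

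\begin{proposition}\label{stable}
Fix $\beta>0$, $L\geq2$ and $a\in\{0,\dots,L-1\}$. Then
\begin{itemize}
\item[(i)] $\lim_{\delta\to0}\limsup_{N\to\infty}\sup_{|\beta'-\beta|\leq\delta}|V_a(\beta')-V_a(\beta)|/N=0$;
\item[(ii)] $\bE\big|\sum_{t\in T_a}v_t-V_a(\beta)\big|=o(N)$;
\item[(iii)] $\liminf_{N\to\infty}V_a(\beta)/N>0$.
\end{itemize}
\end{proposition}

Both propositions rest on log-concavity. We use two classical facts. Marginals of log-concave functions are log-concave \cite{Pr73}. If a probability density on $\R^k$ has the form $e^{-\Phi}$, with $\Phi-\theta|x|^2/2$ convex and $\theta>0$, then every $1$-Lipschitz function has variance at most $1/\theta$ and satisfies \eqref{conc} with $a^2=1/\theta$ \cite{BL76,Led01}.

Given a path $S$ with increments $s=(s_n)_{n\leq N}$, let $\hat\xi_n=\xi_n(\cdot+S_n)$ be the noise seen from $S$. We describe it by its coordinates in an orthonormal basis $(e_i)$ of $L^2(\R^d)$, with $e_i\in C_c^\infty$. If $S$ is independent of $\xi$, then $\hat\xi$ has law $\bbP$ and is independent of $S$. In these variables $Z_N=Z(\hat\xi,s)$, where
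\begin{equation}\label{Zhat}
Z(\hat\xi,s):=\E\Big[e^{\beta\sum_n\hat\xi_n(j_{X_n-S_n})}\Big]=e^{-|s|^2/2}\,\E\Big[e^{-\sum_ns_n\cdot\Delta X_n+\beta\sum_n\hat\xi_n(j_{X_n})}\Big].
\end{equation}

\begin{lemma}\label{logconcave}
Let $\kappa>0$, $0\leq q\leq\kappa$ and $h\in L^2(\R^d)^N$. Let $\nu$ be the probability measure proportional to
\[
e^{\hat\xi(h)}\,Z(\hat\xi,s)^{-q}\,e^{-\kappa|s|^2/2}\,\bbP(\dd\hat\xi)\,\dd s .
\]
Then $\Var_\nu(\hat\xi(g))\leq\|g\|^2$ for all $g\in L^2(\R^d)^N$. If $0<\kappa-q\leq1$, then every bounded $1$-Lipschitz function of $s$ and finitely many coordinates of $\hat\xi$ satisfies \eqref{conc} under $\nu$, with $a^2=1/(\kappa-q)$.
\end{lemma}

\begin{proof}
Replace $h_n$ and the functions $j_x$ by their projections on $e_1,\dots,e_K$, and call the resulting objects $Z_K$ and $\nu_K$. The second formula in \eqref{Zhat} shows that $\log Z_K+|s|^2/2$ is jointly convex in $s$ and in the first $K$ coordinates of the $\hat\xi_n$. Under $\nu_K$ these variables therefore have the density
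\[
\exp\Big(-\tfrac12|\hat\xi|^2-\tfrac12(\kappa-q)|s|^2-\text{a convex function}\Big).
\]
The remaining coordinates are independent standard Gaussians. The two facts above give both claims for $\nu_K$; for the first claim we integrate out $s$.

Under the Gaussian reference measure proportional to $e^{-\kappa|s|^2/2}\bbP(\dd\hat\xi)\dd s$, we have $Z_K\to Z$ in $L^1$. By Jensen's inequality, all negative moments of $Z_K$ are bounded uniformly in $K$. Hence $\nu_K\to\nu$ in total variation, and both claims pass to the limit.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
Let $S=(X+X')/2$ and $\Delta_n=\omega_n(X_n)-\omega_n(X'_n)$. For a set of times $C$, put $\Delta_C=\sum_{n\in C}\Delta_n$.

\step{1}{Conditioning on the difference} Under $\P^{\otimes2}$ the paths $S$ and $D$ are independent, and the increments of $S$ have density proportional to $e^{-|s|^2}$. Under $\bP$, the conditional law of $(\hat\xi,s)$ given $D$ is thus the measure of Lemma \ref{logconcave} with
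\[
\kappa=q=2,\qquad h_n=\beta(j_{D_n/2}+j_{-D_n/2}).
\]
Since $j$ is even, this measure is invariant under $(\hat\xi(\cdot),s)\mapsto(\hat\xi(-\,\cdot),-s)$. That map changes the sign of $\Delta_n=\hat\xi_n(j_{D_n/2}-j_{-D_n/2})$, so $\bE[\Delta_n\,|\,D]=0$. Lemma \ref{logconcave} now gives, for every $C$,
\begin{equation}\label{pair}
\bE\big[\Delta_C^2\,\big|\,D\big]\leq\sum_{n\in C}2\big(1-R(D_n)\big)\leq2|C| .
\end{equation}
In particular $F_N''=\frac12\bE[(\sum_n\Delta_n)^2]\leq N$. The bound $V_a\leq F_N''$ is the law of total variance.

\step{2}{Clusters} Exchanging $X_n$ and $X'_n$ at some of the times changes neither $S$ nor $H_N(X)+H_N(X')$. In the quenched density of the pair, the only factor that changes is $\prod_ne^{J_n}$, where $J_n=D_{n-1}\cdot D_n/2$. Given $D$, and independently of everything else, cut each bond $(n-1,n)$ with probability $e^{-|J_n|-J_n}$. The bond $(0,1)$ is always cut, because $D_0=0$. The cuts divide $\{1,\dots,N\}$ into intervals, which we call clusters.

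In the joint density of the pair and the cuts, a cut bond carries the weight $e^{-|J_n|}$ and an uncut bond carries the weight $e^{J_n}-e^{-|J_n|}$. This density is invariant under exchanging $X$ and $X'$ on any one cluster. Let $\mathcal A$ be the $\sigma$-algebra generated by the environment, the cuts, and the pair up to such exchanges. Given $\mathcal A$, the exchanges on different clusters are independent and fair, and each one changes the sign of the corresponding $\Delta_C$. Hence
\[
2F_N''=\bE\Big[\sum_C\Delta_C^2\Big].
\]
Conditioning also on $(X_n,X'_n)_{n\in\cS_a}$ only reveals the exchanges on the clusters that meet $\cS_a$. Further conditioning decreases the mean conditional variance, so
\[
2V_a=\bE\Big[\Var\Big(\sum_n\Delta_n\,\Big|\,\xi,\,(X_n,X'_n)_{n\in\cS_a}\Big)\Big]\geq\bE\Big[\sum_{C\cap\cS_a=\emptyset}\Delta_C^2\Big].
\]
The bound \eqref{pair} remains valid given the cuts. Writing $C_n$ for the cluster of $n$, we conclude that
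\begin{equation}\label{lost}
F_N''-V_a\leq\sum_{n=1}^N\bP(C_n\cap\cS_a\neq\emptyset).
\end{equation}

\step{3}{The clusters are short} Call the bond $(n-1,n)$ good if $|D_{n-1}|\leq r$ and $|D_n|\leq r$. A good bond is cut with probability at least $e^{-r^2}$, and the expected number of bonds that are not good is at most $2N\sfp_{N,\beta}(r)$. If $|C_n|>2K$, then the $K$ bonds on one of the two sides of $n$ are all uncut. Distinguish whether at least half of them are good, and use Markov's inequality if not. This gives
\[
\frac1N\sum_{n=1}^N\bP(|C_n|>2K)\leq8\,\sfp_{N,\beta}(r)+2\big(1-e^{-r^2}\big)^{K/2}.
\]
A cluster of length at most $2K$, at distance more than $L$ from $0$ and $N$, meets $\cS_a$ for at most $2K$ values of $a$. Averaging \eqref{lost} over $a$, we obtain
\[
\eps_L\leq\frac{2K}L+2\big(1-e^{-r^2}\big)^{K/2}+8\limsup_{N\to\infty}\sup_{\beta\in I}\sfp_{N,\beta}(r).
\]
Let $L\to\infty$, then $K\to\infty$, then $r\to\infty$, and use Proposition \ref{close}.
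\end{proof}

\begin{proof}[Proof of Proposition \ref{stable}]
We now view the noise from $S=X$, and write $\bP_\beta$ to display the temperature. Let $Y_t=(\hat\xi_n,s_n)_{t<n\leq t+L}$, and let $\lambda$ be its law under $\bbP\otimes\P$. Then $v_t=v^\beta(Y_t)$, for a function $v^\beta$ that depends neither on $t$ nor on $N$. This function is $\lambda$-almost surely positive and continuous in $\beta$.

\step{1}{Reduction to Lipschitz functions} By \eqref{ibp},
\[
\bE[\omega_n(X_n)^4]\leq3\,\bE[\omega_n(X_n)^2]+\beta\,\bE|\omega_n(X_n)|^3 .
\]
Thus $\bE[\omega_n(X_n)^4]\leq C$, and $\bE[v_t^2]\leq CL^4$ by conditional Jensen. Under $\bbP\otimes\P$ the variables $(Y_t)_{t\in T_a}$ are independent. By \eqref{apriori}, and the superadditivity and convexity of relative entropy, their average law $\bar\lambda_\beta$ under $\bP_\beta$ satisfies $\Ent(\bar\lambda_\beta\,|\,\lambda)\leq CL$ for large $N$. By \eqref{entineq}, events of small $\lambda$-probability then have small $\bar\lambda_\beta$-probability, uniformly in $N$ and locally uniformly in $\beta$. Applying this to $\{v^\beta\leq c\}$, with $c$ small, proves (iii).

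Given $\eta>0$, truncate $v^\beta$ and approximate it in $L^1(\lambda)$ by a bounded Lipschitz function $\Phi$ of finitely many coordinates. Put $\Psi=\sum_{t\in T_a}\Phi(Y_t)$. By the preceding paragraph, we can choose $\Phi$ so that, for all $\beta'$ close enough to $\beta$ and all large $N$,
\[
\bE_{\beta'}\Big|\sum_{t\in T_a}v^{\beta'}(Y_t)-\Psi\Big|\leq\eta N .
\]
It is therefore enough to prove (i) and (ii) for $\Psi$. Note that $\Psi$ is $C\sqrt N$-Lipschitz, where from now on constants may depend on $\Phi$ and $L$.

\step{2}{Comparison with a tilted measure} For $m\in(0,1]$, let $\bP^m$ have density $Z_{N,\beta}^m/\bbE[Z_{N,\beta}^m]$ with respect to $\bP_\beta$. The law of $(\hat\xi,s)$ under $\bP^m$ is the measure of Lemma \ref{logconcave} with $\kappa=1$, $q=1-m$ and $h_n=\beta j$. Hence
\begin{equation}\label{subgauss}
\log\bE^m\big[e^{\theta(\Psi-\bE^m\Psi)}\big]\leq C\theta^2N/m,\qquad\theta\in\R .
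\end{equation}
Consider $\bP_{\beta'}$ and $\bP^m$ as laws of $(\xi,X)$. By $F_N''\leq N$ and \eqref{conc},
\begin{align*}
\Ent(\bP_{\beta'}\,|\,\bP^m)&=\big[F_N(\beta)-F_N(\beta')-(\beta-\beta')F_N'(\beta')\big]+\big[\log\bbE[Z_{N,\beta}^m]-mF_N(\beta)\big]\\
&\leq\tfrac12\big((\beta-\beta')^2+m^2\beta^2\big)N .
\end{align*}
Combine this with \eqref{subgauss} and \eqref{entineq}, and optimise over $\theta$. We obtain
\begin{equation}\label{means}
\big|\bE_{\beta'}\Psi-\bE^m\Psi\big|\leq C\sqrt m\,N\qquad\text{whenever }|\beta'-\beta|\leq m .
\end{equation}
Applying \eqref{means} to both $\beta'$ and $\beta$, with $m=\delta$, proves (i).

For (ii), note that the event $\{\log Z_{N,\beta}\geq F_N(\beta)-mN\}$ has probability $1-o(1)$. On this event $\dd\bP_\beta/\dd\bP^m\leq e^{Cm^2N}$. By \eqref{subgauss}, for $u>0$,
\[
\bP_\beta\big(|\Psi-\bE^m\Psi|>uN\big)\leq o(1)+2e^{Cm^2N-cmu^2N}.
\]
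This tends to zero if $m$ is a small enough multiple of $u^2$. Together with \eqref{means} and the boundedness of $\Psi/N$, it gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{energy}]
The functions $F_N''/N$ take values in $[0,1]$. By Propositions \ref{local} and \ref{stable}(i), for every $\beta>\beta_c$,
\[
\lim_{\delta\to0}\ \limsup_{N\to\infty}\ \sup_{|\beta'-\beta|\leq\delta}\frac{|F_N''(\beta')-F_N''(\beta)|}N=0 .
\]
By the Arzel\`a-Ascoli argument, every subsequence has a further subsequence along which $F_N''/N$ converges locally uniformly on $(\beta_c,\infty)$ to a continuous function. Since $F_N/N\to f$, integrating twice shows that $f$ is $C^2$ there and that the limit is $f''$. Hence the whole sequence converges. We have $f''\leq1$, and $f''>0$ by Proposition \ref{stable}(iii).

It remains to prove the central limit theorem. Fix $\beta>\beta_c$ and $L$. For each $N$, choose $a$ so that $F_N''-V_a\leq(\eps_L+o(1))N$. Write
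\[
H_N-\la H_N\ra=\sum_{t\in T_a}\zeta_t+\rho,\qquad\rho:=\big\la H_N\,\big|\,X_n,\ n\in\cS_a\big\ra-\la H_N\ra,
\]
where $\zeta_t$ is the energy of $(t,t+L)$ minus its conditional mean. Then $\bE[\rho^2]=F_N''-V_a$. Given the environment and $(X_n)_{n\in\cS_a}$, the $\zeta_t$ are independent and centered, with variances $v_t$. We also have $\bE[\zeta_t^4]\leq CL^4$. A Taylor expansion of the conditional characteristic functions gives, for $\theta\in\R$,
\[
\bbE\,\Big|\Big\la e^{i\theta N^{-1/2}\sum_t\zeta_t}\Big\ra-\Big\la e^{-\theta^2\sum_tv_t/(2N)}\Big\ra\Big|\leq\frac{C_{\theta,L}}{\sqrt N}.
\]
By Proposition \ref{stable}(ii), we may replace $\sum_tv_t$ by $V_a$. Therefore
\[
\limsup_{N\to\infty}\ \bbE\,\Big|\Big\la e^{i\theta(H_N-\la H_N\ra)/\sqrt N}\Big\ra-e^{-\theta^2f''(\beta)/2}\Big|\leq|\theta|\sqrt{\eps_L}+\tfrac12\theta^2\eps_L .
\]
Letting $L\to\infty$, we see that the quenched characteristic function converges in probability at every $\theta$. This completes the proof.
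\end{proof}

\end{document}
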